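\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Invariant densities in exponential maps]{Critical intermittency and invariant densities in exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map is called stochastic if it has an absolutely continuous invariant probability measure of positive entropy. Stochastic maps are abundant among real quadratic maps and among rational maps.

We prove that the complex exponential family $z\mapsto\lambda e^z$ contains no stochastic map, and that none of its members preserves a probability measure equivalent to area. No assumption is made on the orbit of the singular value. The obstruction is a deterministic form of critical intermittency. We also construct a transcendental entire function of finite order that is stochastic, with an invariant probability measure equivalent to area.
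\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the question whether a complex exponential map
\[
f(z)=\lambda e^z,\qquad \lambda\in\C\setminus\{0\},
\]
can be stochastic. Here a map is \emph{stochastic} if it has an invariant probability measure that is absolutely continuous with respect to Lebesgue measure, an \emph{acip} for short, with positive entropy. We show that the answer is negative for every $\lambda$: with respect to any acip, $f$ is invertible and has entropy zero. We also show that the answer is positive for transcendental entire functions in general.

Stochastic maps are the standard model for observable chaos in one dimension. By Jakobson's theorem \cite{j81} they occupy a set of parameters of positive measure in the real quadratic family, and Rees \cite{r86b} proved the analogous result for rational maps. Kotus and \'Swi\k{a}tek \cite{ks08b} obtained acips for a class of transcendental maps with poles, see also \cite{d11}. For transcendental entire functions the earlier results known to us are all negative, and they require control of the singular orbits.

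\subsection{Critical intermittency in Misiurewicz exponential maps}

Homburg, Peters and Rabodonandrianandraina \cite{hpr19}, following work on logistic maps \cite{agh18}, consider random compositions of two rational maps, where a superattracting fixed point of local degree $d$ is sent to a common repelling fixed point. A run of $k$ iterates near the first point has probability $p^k$, and it forces a laminar phase of length of order $d^k$ near the second. If $pd>1$ the mean return time is infinite, and Kac's theorem rules out finite stationary measures away from the fixed point.

An exponential map has a similar mechanism built in. An orbit can run to the right for $k$ iterates, jump far to the left, and land extremely close to the singular value $0$. It then follows the orbit of $0$. If that orbit is bounded, the resulting laminar phase is very long. Dobbs and Skorulski, and independently Kotus and \'Swi\k{a}tek, had already used this to prove the following result. For interval maps with a flat critical point the argument goes back to \cite{bm89}.

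\begin{theorem}[see \cite{ds08,ks08a}]\label{t:known}
Suppose that the orbit of $0$ under $f(z)=\lambda e^z$ is bounded and that Lebesgue almost every orbit is dense. Then $f$ has no acip.
\end{theorem}

At the other extreme is $\lambda=1$, where $0$ escapes rapidly. Laminar phases are then short, and an acip fails to exist for a different reason: almost every orbit accumulates only on the orbit of $0$ and on $\infty$. This is due to Lyubich \cite{l87} and Rees \cite{r86a}, and Hemke \cite{h05} extended it to other rapidly escaping singular orbits. Dobbs \cite{d15} showed that Misiurewicz parameters are density points of the hyperbolic ones, in contrast to the situation in \cite{j81,r86b}.

These results leave room for a stochastic parameter in between, with a singular orbit that grows fast enough to cut laminar phases short and returns often enough to make typical orbits recurrent. To our knowledge this possibility had not been excluded. Along an arbitrary singular orbit, which may be dense in $\C$, there is no upper bound for the rate of expansion, and so there is no useful pointwise lower bound for the length of a laminar phase. We keep the scheme of \cite{hpr19} and replace the pointwise bound by an area estimate that is uniform in $\lambda$. It says that the univalent preimages of a disc under $f^m$ have total area $O(m\log m)$ in the infinite cylinder $\C/2\pi i\mathbb Z$.

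Section~2 contains this estimate and the proof that $f$ is invertible with respect to every acip (Theorem~\ref{t:main}). In section~3 we construct a stochastic entire function from an explicit tree (Theorem~\ref{t:example}). In section~4 we return to exponential maps and prove that their acips have zero entropy (Theorem~\ref{t:entropy}).

\section{Exponential maps on the complex plane}

We first estimate, in terms of Lebesgue measure alone, how long it takes an orbit to reach a given disc along a univalent branch. We then show that a noninvertible acip would make this time integrable.

\medskip

\noindent{\bf Setting.} Fix any $\lambda\ne0$ and let $f(z)=\lambda e^z$, so that $f'=f$. We write $J$ for the Julia set, $\Leb$ or $dA$ for area, and $B(z,r)$ for an open disc. See \cite{b93} for background on entire functions and \cite{w82} for ergodic theory. The letters $C$ and $c$ denote positive constants that may change from line to line. We often use the Koebe one-quarter theorem in the form
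\begin{equation}\label{e:koebe}
\frac{|g'(w)|}{|g(w)-a|}\le\frac4r
\qquad\text{if $g$ is univalent on $B(w,r)$ and omits $a$.}
\end{equation}

Let $U$ be an open disc of radius $\delta$ and let $2U$ be the concentric disc of radius $2\delta$. For $m\ge0$ let $\G_m$ be the set of holomorphic maps $g:2U\to\C$ with $f^m\circ g=\mathrm{id}$. These maps are univalent, and distinct elements of $\G_m$ have disjoint images. Put
\[
A_m=\bigcup_{g\in\G_m}g(U),\qquad R(z)=\inf\{m\ge0 : z\in A_m\},
\]
where $\inf\emptyset=\infty$. Then $A_0=U$. For $m\ge1$ the set $A_m$ is $2\pi i$-periodic and $f(A_m)\subset A_{m-1}$.

\subsection{Univalent preimages}

\begin{lemma}\label{l:area}
For $m\ge1$ let $\alpha_m$ be the area of the part of $A_m$ in a horizontal strip of height $2\pi$. Then
\[
\alpha_m\le Cm\log(m+1),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. For $a\in\C$ let $A_m(a)$ be the union of the sets $g(U)$ over those $g\in\G_m$ that omit $a$ on $2U$. Define
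\[
\beta_m=\sup_{a\in\C}\int_{A_m(a)}\frac{dA(z)}{|z-a|^2}.
\]
If $g\in\G_m$ omits $a$, then \eqref{e:koebe} gives
\begin{equation}\label{e:one}
\int_{g(U)}\frac{dA(z)}{|z-a|^2}=\int_U\frac{|g'|^2}{|g-a|^2}\,dA\le16\pi .
\end{equation}
In particular $\beta_0\le16\pi$.

Let $m\ge1$. We have $f(A_m)\subset A_{m-1}(0)$, and $f$ is injective on an open horizontal strip of height $2\pi$, with Jacobian $|f|^2$. Hence
\begin{equation}\label{e:ab}
\alpha_m\le\beta_{m-1}.
\end{equation}
For $g\in\G_m$ we have $g'=(f\circ g)'/(f\circ g)$. Applying \eqref{e:koebe} to $f\circ g$, which omits $0$, we get $|g'|\le4/\delta$ on $U$. So $g(U)$ has diameter at most $8$.

Fix $a\in\C$. We divide $A_m(a)$ into three parts.

The first part lies outside $B(a,1)$. For $r\ge1$ periodicity gives
\[
\Leb(A_m\cap B(a,r))\le\min\{\pi r^2,2\alpha_m r\}.
\]
Summing over the annuli $2^k\le|z-a|<2^{k+1}$, the integral over this part is at most
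\[
\sum_{k\ge0}\min\{4\pi,2^{2-k}\alpha_m\}\le C\log(2+\alpha_m).
\]

The second part lies in $B(a,1)$ and comes from the branches $g$ for which $f\circ g$ takes the value $f(a)$. This condition determines $f\circ g\in\G_{m-1}$, so these branches differ by constants in $2\pi i\mathbb Z$. By the diameter bound, at most two of the sets $g(U)$ meet $B(a,1)$. By \eqref{e:one} the second part contributes at most $32\pi$.

The third part is the remainder. It lies in $B(a,1)$, and $f$ maps it injectively into $A_{m-1}(f(a))$. On $B(a,1)$ we have
\[
\frac{|f'(z)|^2}{|f(z)-f(a)|^2}=\frac1{|1-e^{a-z}|^2}\ge\frac1{|z-a|^2}-\frac{C}{|z-a|}.
\]
The last term is integrable over $B(a,1)$. A change of variables shows that the third part contributes at most $\beta_{m-1}+C$.

Adding up and using \eqref{e:ab}, we obtain
\begin{equation}\label{e:rec}
\beta_m\le\beta_{m-1}+C\log(2+\beta_{m-1}).
\end{equation}
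Thus the increments of $\sqrt{2+\beta_m}$ are bounded above, and $\beta_m\le C(m+1)^2$. Inserting this in the logarithm in \eqref{e:rec} gives $\beta_m\le C(m+1)\log(m+2)$. Now use \eqref{e:ab}.
\end{proof}

By a \emph{box} we mean a closed square of side $2\pi$ with sides parallel to the axes.

\begin{theorem}\label{t:tail}
There is an absolute constant $c>0$ with the following property. For every $\lambda$ and every disc $U$ there is $x_*>0$ such that each box $Q\subset\{\re z\ge x_*\}$ satisfies
\[
\Leb\{z\in Q: R(z)>n\}\ge\frac{c}{\log n}\qquad\text{for all } n\ge2 .
\]
In particular $\int_QR\,dA=\infty$.
\end{theorem}

\begin{proof}
Let $\kappa=1/(80\pi^2)$. Choose $x_*\ge2\pi$ so that $U\subset\{\re z<x_*\}$ and $|\lambda|e^x\ge x^{1/\kappa}$ for all $x\ge x_*$. Fix $n\ge2$. For $x\ge x_*$ let $p(x)$ be the infimum, over all boxes $Q\subset\{\re z\ge x\}$, of the proportion of $Q$ on which $R>n$.

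Take such a box, with left side on $\re z=s$, and put $r=|\lambda|e^s\ge x^{1/\kappa}$. The annulus $f(Q)$ contains the square $S=[r,2r]\times[0,r]$, on which $|w|^2\le5r^2$. As $Q$ misses $U$, we have $R\ge R\circ f$ on $Q$. Therefore
\begin{equation}\label{e:step}
\frac{\Leb(Q\cap\{R>n\})}{\Leb(Q)}\ge4\kappa\,\frac{\Leb(S\cap\{R>n\})}{\Leb(S)} .
\end{equation}
At least a quarter of $S$ can be tiled by boxes, and so
\begin{equation}\label{e:climb}
p(x)\ge\kappa\,p(x^{1/\kappa}).
\end{equation}

On the other hand, $S$ misses $U$ and is covered by at most $r$ horizontal strips of height $2\pi$. Lemma~\ref{l:area} gives
\[
\Leb(S\cap\{R\le n\})\le r\sum_{m=1}^n\alpha_m\le C_1n^3r
\]
for an absolute constant $C_1\ge1$. By \eqref{e:step} it follows that $p(x)\ge\kappa$ whenever $x\ge x_*$ and $x\ge2C_1n^3$.

Let $k$ be the least integer with $\kappa^{-k}\ge\log(2C_1n^3)$. Then $x_*^{\kappa^{-k}}\ge2C_1n^3$, and $k$ applications of \eqref{e:climb} yield
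\[
p(x_*)\ge\kappa^{k+1}\ge\frac{\kappa^2}{\log(2C_1n^3)} . \qedhere
\]
\end{proof}

\begin{remark}
The theorem does not say whether $R$ is finite almost everywhere. This is why it covers both situations described in the introduction, long laminar phases and lack of recurrence, without having to distinguish them.
\end{remark}

\subsection{Invariant densities}

\begin{theorem}\label{t:main}
Let $\lambda\in\C\setminus\{0\}$ and let $\mu$ be an acip for $f(z)=\lambda e^z$. Then
\begin{enumerate}
\item $f$ is injective on a Borel set of full $\mu$-measure;
\item there is no open set meeting $J$ on which the density of $\mu$ is positive almost everywhere.
\end{enumerate}
In particular, no exponential map preserves a probability measure equivalent to Lebesgue measure.
\end{theorem}

As in \cite{hpr19}, the contradiction will come from Kac's theorem. The following form needs no ergodicity. The case $N>1$ follows from the case $N=1$ because the first return map preserves the restricted measure.

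\begin{theorem}[Kac, see \cite{vo16}]\label{t:kac}
Let $\sigma$ be an invertible measure preserving map of a probability space $(\Omega,\hat\mu)$, and let $\hat\mu(Y)>0$. Then the time $\tau_N$ of the $N$th return to $Y$ satisfies $\int_Y\tau_N\,d\hat\mu\le N$.
\end{theorem}

Let $\rho:\C\to[0,\infty)$ be a Borel density for $\mu$. Invariance means that
\begin{equation}\label{e:pf}
\rho(w)=\sum_{f(z)=w}\frac{\rho(z)}{|f'(z)|^2}
\end{equation}
for almost every $w$. Let $X$ be the set of points along whose whole forward orbit $\rho$ is positive and \eqref{e:pf} holds. Then $\mu(X)=1$ and $f(X)\subset X$. For $z\in X$ put
\begin{equation}\label{e:q}
q_n(z)=\frac{\rho(z)}{|(f^n)'(z)|^2\,\rho(f^n(z))},\qquad\text{so that}\qquad q_n=\prod_{j=0}^{n-1}q_1\circ f^j .
\end{equation}
By \eqref{e:pf} we have $0<q_1\le1$, and $f$ is injective on $\{q_1=1\}$. We will prove that
\begin{equation}\label{e:goal}
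q_1=1\qquad\mu\text{-almost everywhere.}
\end{equation}

Let $\Omega$ be the space of two-sided orbits $\hat z=(z_n)_{n\in\mathbb Z}$ in $X$, with the left shift $\sigma$. The natural extension of $\mu$ is the $\sigma$-invariant probability measure $\hat\mu$ on $\Omega$ for which every coordinate has law $\mu$. For a disc $U$ define
\[
Y_n=\{\hat z: z_{-n}\in A_n\},\qquad Y=\bigcap_{n\ge0}Y_n .
\]
The sets $Y_n$ decrease with $n$.

In the next two lemmas we suppose that \eqref{e:goal} fails. Birkhoff's theorem for $\sigma^{-1}$, applied to $\max\{\log q_1(z_0),-1\}$, then gives $\varepsilon>0$ and a set $\Omega_0\subset\Omega$ of positive measure such that
\begin{equation}\label{e:decay}
q_n(z_{-n})\le e^{-\varepsilon n}\qquad\text{for $\hat z\in\Omega_0$ and all large $n$, depending on $\hat z$.}
\end{equation}
We cannot appeal to Pesin theory, since $\log|f'|$ is not known to be integrable. We use a counting argument instead, modelled on the lifting of measures to Markov extensions \cite{k89,bt07}.

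\begin{lemma}\label{l:disc}
There is a disc $U$ that meets $J$ and for which $\hat\mu(Y\cap\Omega_0)>0$.
\end{lemma}

\begin{proof}
Let $E_n$ be the set of $z\in\C$ for which there are a disc $D$ centred at $f^n(z)$ and an inverse branch $g:D\to\C$ of $f^n$ with $g(f^n(z))=z$ and $0\in g(D)$. This set is open.

The map $f^n$ is injective on $E_n$. Indeed, if two points of $E_n$ have the same image, their discs are concentric and both contain $f^n(0)$. Both branches send $f^n(0)$ to $0$, so they agree on the smaller disc, and in particular at its centre. It follows from \eqref{e:q} that
\[
\mu(E_n\cap\{q_n\le e^{-\varepsilon n}\})\le e^{-\varepsilon n}\int_{E_n}|(f^n)'|^2\,\rho\circ f^n\,dA\le e^{-\varepsilon n}.
\]
By the Borel--Cantelli lemma and \eqref{e:decay}, for almost every $\hat z\in\Omega_0$ there is $N$ such that $z_{-n}\notin E_n$ for all $n\ge N$.

For such $\hat z$, let $g_n$ be the local inverse of $f^n$ that sends $z_0$ to $z_{-n}$. Choose a disc $D$ centred at $z_0$ on which $g_0,\dots,g_N$ are defined. If $n\ge N$ and $g_n$ is defined on $D$, then it omits $0$, because $z_{-n}\notin E_n$. So $g_{n+1}$ is defined on $D$ too, as a logarithm of $g_n/\lambda$. Hence $\hat z\in Y$ for each disc $U$ with $z_0\in U$ and $2U\subset D$. We may take $U$ with rational centre and radius, so one such disc has $\hat\mu(Y\cap\Omega_0)>0$.

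Choose a compact set $L\subset U$ and $\eta>0$ so that the set of $\hat z\in Y\cap\Omega_0$ with $z_0\in L$ and $\rho(z_0)\ge\eta$ has positive measure. Some $\hat z$ in this set returns to it under $\sigma^{-n}$ for infinitely many $n$. For large such $n$,
\[
z_{-n}\in L,\qquad f^n(z_{-n})=z_0,\qquad|(f^n)'(z_{-n})|^2\ge\eta e^{\varepsilon n}/\rho(z_0).
\]
By Marty's criterion the iterates of $f$ are not normal on $U$.
\end{proof}

Fix this disc $U$. The next lemma plays the role of Ledrappier's description of densities along unstable manifolds \cite{le81}.

\begin{lemma}\label{l:lower}
There is $c>0$ such that $\hat\mu(Y\cap\{z_0\in E\})\ge c\Leb(E)$ for every Borel set $E\subset U$.
\end{lemma}

\begin{proof}
We may assume $\Leb(E)>0$. Define $\varphi_n$ on $A_n$, up to a $\mu$-null set, by giving it the value $\mu(g(E))/\mu(g(U))$ on $g(U)$ for each $g\in\G_n$. Then
\begin{equation}\label{e:phi}
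\hat\mu(Y_n\cap\{z_0\in E\})=\sum_{g\in\G_n}\mu(g(E))=\int_{Y_n}\varphi_n(z_{-n})\,d\hat\mu .
\end{equation}
By the Koebe distortion theorem, $|g'|$ varies on $U$ by at most an absolute factor $K$. Put $t=\Leb(E)/(4K^4\Leb(U))$. If $w\in U$, $z=g(w)$ and $s=2K\delta|g'(w)|$, then
\[
g(U)\subset B(z,s),\qquad\Leb(g(E))\ge t\Leb(B(z,s)).
\]

For $\eta>0$ let $Z_\eta$ be the set of $z$ with $\rho(z)\ge\eta$ and
\[
\int_{B(z,r)}|\rho-\rho(z)|\,dA\le\frac t2\,\rho(z)\Leb(B(z,r))\qquad\text{for all }r<\eta .
\]
By the Lebesgue differentiation theorem, $\mu(Z_\eta)\to1$ as $\eta\to0$. If $z=g(w)\in Z_\eta$ and $s<\eta$, then
\[
\mu(g(E))\ge\frac t2\rho(z)\Leb(B(z,s)),\qquad\mu(g(U))\le2\rho(z)\Leb(B(z,s)),
\]
and so $\varphi_n(z)\ge t/4$.

Apply this with $w=z_0$ and $z=z_{-n}$, for $\hat z\in Y\cap\Omega_0$. If $z_{-n}\in Z_\eta$, then \eqref{e:q} gives
\[
|g'(z_0)|^2\le q_n(z_{-n})\rho(z_0)/\eta .
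\]
By \eqref{e:decay} the right side tends to zero pointwise on $\Omega_0$. Letting $n\to\infty$ in \eqref{e:phi}, we find
\[
\hat\mu(Y\cap\{z_0\in E\})\ge\frac t4\bigl(\hat\mu(Y\cap\Omega_0)-\mu(\C\setminus Z_\eta)\bigr).
\]
Now let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that \eqref{e:goal} fails, and take $U$ and $Y$ as above. Let $N\ge1$. If $m\ge N$ and $\sigma^m\hat z\in Y$, then $z_N\in A_{m-N}$. Since $\tau_N\ge N$, this gives $R(f^N(z_0))\le\tau_N(\hat z)$ on $Y$. By Lemma~\ref{l:lower} and Theorem~\ref{t:kac},
\[
c\int_UR\circ f^N\,dA\le\int_Y\tau_N\,d\hat\mu\le N .
\]
As $f^N$ is a local diffeomorphism, $R$ is integrable near every point of $f^N(U)$.

The maps $f^N$, $N\ge1$, omit $0$ and $\infty$ and are not normal on $U$. By Montel's theorem the sets $f^N(U)$ cover $\C\setminus\{0\}$. Thus $R$ is integrable on every compact subset of $\C\setminus\{0\}$, contradicting Theorem~\ref{t:tail}. This proves \eqref{e:goal}, and with it item~(1).

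Suppose that $\rho>0$ almost everywhere on an open set meeting $J$. By \eqref{e:pf} and Montel's theorem, $\rho>0$ almost everywhere on $\C$. A set of full $\mu$-measure then has full Lebesgue measure, so it contains two points $z$ and $z+2\pi i$. This contradicts item~(1) and proves item~(2).
\end{proof}

\begin{remark}
Invertible acips do occur. For $\lambda=\zeta e^{-\zeta}$ the point $\zeta$ is fixed with multiplier $\zeta$. If $\zeta=e^{2\pi i\alpha}$ with $\alpha$ Diophantine there is a Siegel disc, and area in the linearizing coordinate gives an acip. So one cannot conclude in Theorem~\ref{t:main} that $\mu$ does not exist.
\end{remark}

\section{Finite order example}

Every transcendental entire function has points that escape at a superexponential rate, so one might expect Theorem~\ref{t:main} to hold for all such functions. It does not.

\begin{theorem}\label{t:example}
There is a transcendental entire function of finite order, with two singular values, that preserves a probability measure equivalent to Lebesgue measure on $\C$. This measure has positive entropy.
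\end{theorem}

Two properties will remove the intermittency. All inverse singularities in $\C$ are critical points of bounded degree, which keeps laminar phases short. In addition, at every large scale a definite proportion of the plane is mapped into a fixed disc. A condition of this second kind was used by Eremenko and Lyubich \cite{el92} to show that escaping sets have zero area. We obtain the function from a plane tree, a method developed in \cite{bi15,c21}, but we do not need the results of those papers.

\subsection{An entire function from a tree}

Start with a ray, the \emph{spine}, with vertices $v_0,v_1,\dots$ and edges $e_n=[v_n,v_{n+1}]$. For each $n\ge1$ attach a full binary tree $T_n$ of depth $n$ with root $v_n$, always on the same side of the spine. Attach its mirror image on the other side. The result is a plane tree $T$ with one end and with valences at most $6$. The tree $T_n$ has $2^n$ leaves and $2^{n+1}-2$ edges.

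Cutting the plane along $T$ gives a closed half-plane. Its boundary is described by the walk $\gamma:\mathbb R\to T$ around $T$. This walk has $\gamma(0)=v_0$, runs along one side of one edge on each interval $[j,j+1]$, and $\gamma(-x)$ is the mirror image of $\gamma(x)$. With $b_n=2^{n+3}-3n-8$ we have
\[
e_n=\gamma([b_n,b_n+1]),\qquad T_n=\gamma([b_{n-1}+1,b_n]),
\]
and $2^{n+1}\le b_n<2^{n+3}$ for $n\ge1$.

Let $\Sigma$ be the closed upper half-plane, with real points $x,x'$ identified when $\gamma(x)=\gamma(x')$. It is homeomorphic to the plane. Closed walks in a tree have even length, so the two sides of an edge are glued by a map $w\mapsto2j-w$ with $j\in\mathbb Z$. Hence $\Sigma$ is a Riemann surface, and $\cos\pi w$ descends to a holomorphic function $F$ on $\Sigma$. We regard $T$ as the subset $F^{-1}([-1,1])$ of $\Sigma$. Its vertices are the points where $F=\pm1$.

For a vertex $v$ of valence $k$, let $D_v$ be the component of $F^{-1}(B(F(v),2))$ containing $v$. It consists of $k$ bounded pieces of the half-plane, glued cyclically around $v$, each mapped onto $B(F(v),2)$ slit along a radius. So there is a conformal map $\psi_v$ from the unit disc $\D$ onto $D_v$ with
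\begin{equation}\label{e:psi}
F(\psi_v(\zeta))=F(v)(1-2\zeta^k),\qquad k\le6 .
\end{equation}
The sets $D_v$ are all the components of the preimages of $B(1,2)$ and $B(-1,2)$. Each contains exactly one vertex, and each point lies in at most two of them. Since $F$ is also a covering over $\C\setminus[-1,1]$, it is a covering over $\C\setminus\{\pm1\}$.

We write $\E(u)=\int|\nabla u|^2\,dA$ for the Dirichlet integral, which is conformally invariant.

\begin{lemma}\label{l:type}
The surface $\Sigma$ is conformally equivalent to $\C$.
\end{lemma}

\begin{proof}
Let $n\ge1$ and $w=re^{i\theta}$ with $0\le\theta\le\pi/2$. Define $u_n(w)$ to be $1$ for $r\le b_n-2^{n-1}\theta$, to be $0$ for $r\ge b_n+1+2^{n-1}\theta$, and to be affine in $r$ in between. Extend it by $u_n(-\bar w)=u_n(w)$. It respects the identifications, so it defines a continuous, piecewise smooth function on $\Sigma$ with compact support.

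In the first quadrant the transition region has radial width $1+2^n\theta$ and lies in $2^n\le r\le2^{n+4}$. There $|\nabla u_n|\le C/(1+2^n\theta)$. Hence
\[
\E(u_n)\le C\int_0^{\pi/2}\frac{2^n\,d\theta}{1+2^n\theta}\le Cn .
\]
The transition regions are disjoint for different $n$. With $H_N=\sum_{n\le N}1/n$, the function $H_N^{-1}\sum_{n\le N}u_n/n$ has compact support, equals $1$ on $\{|w|\le2\}$, and has Dirichlet integral at most $C/H_N$, which tends to $0$. On the unit disc this is impossible, by the Poincar\'e inequality. The lemma follows from the uniformization theorem.
\end{proof}

We identify $\Sigma$ with $\C$, so that $F$ is a transcendental entire function. The map $w\mapsto-\bar w$ induces an anticonformal involution of $\C$ with fixed points, that is, a reflection in a line. We can therefore normalize so that $v_0=0$, the spine is $(-\infty,0]$, and the imaginary $w$-axis becomes $[0,\infty)$. Then $F(\bar z)=\overline{F(z)}$.

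\begin{lemma}\label{l:path}
There is a constant $C_2$ with the following property. For every $n\ge1$ and every Lipschitz function $u:\C\to\mathbb R$, there is a path from $e_n$ to $[0,\infty)$ on which $|F|\le\exp(2^{n+3}\pi)$ and on which the oscillation of $u$ is at most $C_2\E(u)^{1/2}$.
\end{lemma}

\begin{proof}
For a vertex $v$ and $1<t<2$ consider the Jordan curve
\[
\Gamma_v(t)=\{z\in D_v:|F(z)-F(v)|=t\}.
\]
It meets every edge at $v$. If $v$ and $v'$ are adjacent, the lift of $B(1,2)\cap B(-1,2)$ along their common edge lies in $D_v\cap D_{v'}$. The circles $|w\pm1|=t$ meet in this lens, so $\Gamma_v(t)$ meets $\Gamma_{v'}(t)$. Let $\E_v$ be the Dirichlet integral of $u$ over $D_v$. The coarea formula, the Cauchy--Schwarz inequality and \eqref{e:psi} give
\begin{equation}\label{e:coarea}
\int_1^2\int_{\Gamma_v(t)}|\nabla u|\,|dz|\,dt\le\int_{D_v}|\nabla u|\,|F'|\,dA\le(24\pi\E_v)^{1/2}.
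\end{equation}

Let $\ell=\gamma(j)$, with $j>0$, be a leaf of $T_n$. For $j<s<j+\frac12$, let $\Lambda_s$ be the image in $\Sigma$ of the quarter circle $\{se^{i\theta}:0\le\theta\le\pi/2\}$. It starts inside $\Gamma_\ell(t)$ and ends on $[0,\infty)$, at a point where $F=\cosh\pi s>3$. So it meets $\Gamma_\ell(t)$.

Consider the union of $\Lambda_s$ and the curves $\Gamma_v(t)$, with $v$ running over the branch of $T_n$ from $v_n$ to $\ell$. It is path connected, it joins $e_n$ to $[0,\infty)$, and $|F|\le\exp(2^{n+3}\pi)$ on it. The oscillation of $u$ on it is at most
\begin{equation}\label{e:osc}
\sum_v\int_{\Gamma_v(t)}|\nabla u|\,|dz|+\int_{\Lambda_s}|\nabla u|\,|dz| .
\end{equation}

Choose $t$, $\ell$ and $s$ uniformly at random. Each of the $2^i$ vertices of depth $i$ lies on the branch with probability $2^{-i}$. By \eqref{e:coarea}, the mean of the sum in \eqref{e:osc} is at most
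\[
C\sum_{i=0}^n2^{-i}\sum_{v\text{ of depth }i}\E_v^{1/2}\le C\sum_{i=0}^n2^{-i/2}\,(2\E(u))^{1/2}\le C\E(u)^{1/2}.
\]
We compute the mean of the last term in the coordinate $w$. It is at most $2^{1-n}$ times the integral of $|\nabla u|$ over a quarter disc of radius $2^{n+3}$. By the Cauchy--Schwarz inequality this is again at most $C\E(u)^{1/2}$. Some choice of $t,\ell,s$ therefore gives the required bound.
\end{proof}

\begin{lemma}\label{l:discs}
The function $F$ has finite order. Moreover there are $C>0$, $0<c<1/2$ and points $a_n\to\infty$, with $|a_n|\le|a_{n+1}|\le C|a_n|$, such that the discs $\Delta_n=B(a_n,c|a_n|)$ are pairwise disjoint and $|F|<1$ on each of them.
\end{lemma}

\begin{proof}
Let $n\ge1$ and $\varepsilon_n=|v_{n+1}-v_n|/|v_n|$. Suppose $\varepsilon_n<1$. Let $u$ be $1$ on $B(v_n,\varepsilon_n|v_n|)$, be $0$ outside $B(v_n,|v_n|)$, and be affine in $\log|z-v_n|$ in between. Then $u=1$ on $e_n$, $u=0$ on $[0,\infty)$, and $\E(u)=2\pi/\log(1/\varepsilon_n)$. Lemma~\ref{l:path} bounds $\E(u)$ from below. Thus in all cases
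\begin{equation}\label{e:long}
|v_{n+1}|-|v_n|=|v_{n+1}-v_n|\ge c|v_n| .
\end{equation}

Let $a_n$ be the zero of $F$ on $e_n$, and let $h_n:\D\to\C$ be the inverse branch of $F$ with $h_n(0)=a_n$. Let $v$ be either endpoint of $e_n$. By \eqref{e:psi} we have $a_n=\psi_v(\zeta)$ with $\zeta^6=1/2$, and $|h_n'(0)|$ is a fixed multiple of $|\psi_v'(\zeta)|$. The Koebe distortion theorem gives $|a_n-v|\le C|h_n'(0)|$. Since $\psi_v$ omits the vertex $0$, \eqref{e:koebe} shows that $|a_n|/|v|$ is bounded above and away from zero. It follows that $|a_{n+1}|\le C|a_n|$ and, by \eqref{e:long}, that $|h_n'(0)|\ge c|a_n|$. The sets $h_n(\D)$ are pairwise disjoint, and the one-quarter theorem provides the discs $\Delta_n\subset h_n(\D)$.

To bound the order, fix $M>1$ with $C_2^2\cdot2\pi/\log M<1$. Let $u$ be $0$ on $B(0,|v_n|/M)$, be $1$ outside $B(0,|v_n|)$, and be affine in $\log|z|$ in between. The path given by Lemma~\ref{l:path} starts where $u=1$, so it avoids $B(0,|v_n|/M)$. Together with its complex conjugate it forms a closed curve with odd winding number around this disc. By the maximum principle $\log|F|\le2^{n+3}\pi$ on the disc. By \eqref{e:long} the numbers $|v_n|$ grow at least geometrically, so $F$ has finite order.
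\end{proof}

\subsection{The invariant measure}

The vertex $0$ and all leaves have valence one and lie at even distance from $0$ in $T$. At these points $F=1$ and $F'\ne0$. Choose a leaf $\ell$ with $|\ell F'(0)|>2$ and define
\[
G(z)=\frac\ell2\,(1-F(z)).
\]
The singular values of $G$ are $0$ and $\ell$. Both are mapped, with nonzero derivative, to $0$, which is a repelling fixed point.

\begin{proof}[Proof of Theorem~\ref{t:example}]
We show that $G$ has the stated properties, by the usual method of averaging with distortion control. Let $\mu_0$ be normalized spherical area and let $\mu_n=(G^n)_*\mu_0$. No constant below depends on $n$.

Each $G^n$ is a covering over $\C\setminus\{0,\ell\}$. Let $\psi:\D\to\C\setminus\{0,\ell\}$ be univalent. The measure $E\mapsto\mu_n(\psi(E))$ on $\D$ has density
\[
\sum_h\frac{|h'|^2}{\pi(1+|h|^2)^2},
\]
where $h$ runs over the holomorphic solutions of $G^n\circ h=\psi$. Each $h$ is univalent and omits $0$. By the Koebe distortion theorem and \eqref{e:koebe}, both $|h'|$ and $|h|$ vary by a bounded factor on $B(0,2^{-1/6})$. Hence so does the density, with a bound independent of $\psi$. We call this the distortion bound. In particular, the density of $\mu_n$ varies by a bounded factor on every disc whose double avoids $0$ and $\ell$.

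We first show that no mass accumulates at the singular values. Let $r<|\ell|/2$ and let $v\notin\{0,\ell\}$ be a vertex of valence $k$. By \eqref{e:psi}, the part of $D_v$ that $G$ maps into $B(G(v),r)$ is $\psi_v(B(0,(r/|\ell|)^{1/k}))$. By the distortion bound, its $\mu_n$-measure is at most $Cr^{1/3}\mu_n(D_v)$. Summing over the vertices with $G(v)=\ell$ gives
\[
\mu_n(B(\ell,r))\le Cr^{1/3},
\]
and after enlarging $C$ this holds for all $n\ge0$ and $r>0$. The preimage of $B(0,r)$ has two further components, at $0$ and at $\ell$. For small $r$ they lie in $B(0,\vartheta r)$ and $B(\ell,Cr)$, with a fixed $\vartheta<1$. So
\[
\mu_{n+1}(B(0,r))\le\mu_n(B(0,\vartheta r))+Cr^{1/3}.
\]
Iterating, we obtain for all small $r$ and all $n$
\begin{equation}\label{e:sing}
\mu_n\bigl(B(0,r)\cup B(\ell,r)\bigr)\le Cr^{1/3}.
\end{equation}

Next we show that not all mass escapes to infinity. For large $j$, the union of $\Delta_j$ and the annulus $\{|a_j|\le|z|\le|a_{j+1}|\}$ is connected and is covered by a bounded number of discs whose doubles avoid $0$ and $\ell$. By Lemma~\ref{l:discs} and the distortion bound, the $\mu_n$-measure of this annulus is at most $C\mu_n(\Delta_j)$. The discs $\Delta_j$ are disjoint, and $G$ maps them into $B(0,|\ell|)$. Summing over $j$, we find a closed disc $L\supset B(0,|\ell|)$ such that
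\begin{equation}\label{e:return}
1-\mu_n(L)\le C\mu_{n+1}(L)\qquad\text{for all }n .
\end{equation}

Let $\nu$ be a vague limit on $\C$ of a subsequence of the averages $\nu_N=\frac1N\sum_{n<N}\mu_n$. It is a finite measure. By \eqref{e:return} it is nonzero, and by \eqref{e:sing} it gives no mass to $\{0,\ell\}$. On each compact subset of $\C\setminus\{0,\ell\}$ the densities of the $\nu_N$ vary by a bounded factor, independent of $N$. Hence $\nu$ is equivalent to Lebesgue measure.

For continuous $\varphi\ge0$ with compact support we have, along the subsequence,
\[
\int\varphi\circ G\,d\nu\le\liminf\int\varphi\circ G\,d\nu_N=\lim\int\varphi\,d\nu_N=\int\varphi\,d\nu .
\]
So $G_*\nu\le\nu$. The two measures have the same finite mass and are therefore equal. Normalizing $\nu$ gives the invariant probability measure.

Finally, $G$ maps the disjoint open sets $h_1(\D)$ and $h_2(\D)$ conformally onto the same disc, so it is not injective on any set of full measure. A measure preserving map of a standard probability space with zero entropy is invertible modulo null sets, see \cite[Chapter~4]{w82}. Thus the entropy is positive.
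\end{proof}

\section{Vanishing entropy}

We return to $f(z)=\lambda e^z$. By \eqref{e:goal}, the density $\rho$ of any acip $\mu$ satisfies
\begin{equation}\label{e:cob}
|(f^n)'(z)|^2=\frac{\rho(z)}{\rho(f^n(z))}\qquad\text{for all }n\ge0,
\end{equation}
on a forward invariant set $X'$ of full measure. So derivatives do not grow. The phase space is not compact and $\log|f'|$ is unbounded, so we estimate the entropy directly instead of using Ruelle's inequality. Let $P$ be the closure in $\C$ of $\{f^j(0):j\ge0\}$.

\begin{theorem}\label{t:entropy}
Let $\lambda\in\C\setminus\{0\}$ and let $\mu$ be an acip for $f(z)=\lambda e^z$. Then
\begin{enumerate}
\item $\frac1n\log|(f^n)'|\to0$ in $\mu$-measure;
\item $h_\mu(f)=0$;
\item $\mu(J\setminus P)=0$.
\end{enumerate}
In particular, no exponential map is stochastic.
\end{theorem}

\begin{proof}
Item~(1) follows from \eqref{e:cob}, because the law of $\log\rho\circ f^n$ under $\mu$ does not depend on $n$.

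For item~(2), let $\xi$ be a partition of $\C$ into finitely many squares and the complement of their union. Let $k$ be its cardinality. An increasing sequence of such partitions generates the Borel $\sigma$-algebra, so it suffices to prove $h_\mu(f,\xi)=0$. Given $0<\varepsilon<1$, choose $M$ so large that
\[
W=\{z\in X':|z|\le M,\ M^{-1}\le\rho(z)\le M,\ \operatorname{dist}(z,\partial\xi)\ge M^{-1}\}
\]
has measure at least $1-\varepsilon^2$. Let $W_n$ be the set of $z\in W$ such that
\begin{itemize}
\item $f^n(z)\in W$;
\item $f^j(z)\in W$ for all but at most $\varepsilon n$ of the indices $0\le j<n$;
\item $B(f^n(z),1/n)$ contains none of the points $0,f(0),\dots,f^{n-1}(0)$.
\end{itemize}
Invariance, Markov's inequality and the bound $\rho\le M$ on $W$ give
\[
\mu(\C\setminus W_n)\le2\varepsilon^2+\varepsilon+\pi M/n\le4\varepsilon
\]
for large $n$.

Let $z\in W_n$. By the third condition, for $0\le j<n$ the inverse branch $g_j$ of $f^{n-j}$ that sends $f^n(z)$ to $f^j(z)$ is defined on $B(f^n(z),1/n)$. If $f^j(z)\in W$, then \eqref{e:cob} gives $M^{-1}\le|g_j'(f^n(z))|\le M$. Apply Koebe's theorems to the concentric disc of half the radius. Its image under $g_0$ contains $B(z,1/(8Mn))$. If $f^j(z)\in W$, its image under $g_j$ lies in $B(f^j(z),CM/n)$, and for large $n$ this is inside a single element of $\xi$. Therefore $B(z,1/(8Mn))$ meets at most $k^{\varepsilon n}$ elements of $\xi^n=\bigvee_{j<n}f^{-j}\xi$.

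The set $W_n$ is covered by at most $CM^4n^2$ such discs with centres in $W_n$. Conditioning on $W_n$ and its complement, we obtain
\[
H_\mu(\xi^n)\le\log2+\log(CM^4n^2k^{\varepsilon n})+4\varepsilon n\log k .
\]
Thus $h_\mu(f,\xi)\le5\varepsilon\log k$. As $\varepsilon$ was arbitrary, item~(2) follows.

For item~(3), suppose $\mu(J\setminus P)>0$. By Poincar\'e recurrence there are $z\in J\cap X'$ and $M>0$ such that, for infinitely many $n$,
\[
|f^n(z)|\le M,\qquad\operatorname{dist}(f^n(z),P)\ge M^{-1},\qquad\rho(f^n(z))\ge M^{-1}.
\]
For these $n$, the inverse branch of $f^n$ along the orbit of $z$ is defined on $B(f^n(z),1/M)$. By \eqref{e:cob} its derivative at the centre is bounded below. The one-quarter theorem gives a fixed disc around $z$ on which infinitely many iterates are uniformly bounded. But repelling periodic points are dense in $J$ \cite{b93}, and at such a point $|(f^n)'|\to\infty$. This contradicts Cauchy's estimate.
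\end{proof}

\begin{remark}
By item~(3), if $P$ has zero area then $J$ carries no acip at all, whether or not $P$ is bounded. This contains Theorem~\ref{t:known}: under its hypotheses $J=\C$, and no point of $P$ has a dense orbit, so $P$ has zero area. We do not decide whether an invertible acip of zero entropy can be carried by a set $J\cap P$ of positive area.
\end{remark}

\end{document}
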